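\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Th}{Theorem}
\newtheorem*{ThA}{Theorem A}
\newtheorem{Lma}{Lemma}[section]
\newtheorem{Rm}{Remark}
\newtheorem{OP}{Open Problem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\p}{\partial}
\newcommand{\Eh}{E_{\mathrm{hor}}}
\newcommand{\Ev}{E_{\mathrm{ver}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}

\title{Everywhere discontinuous Yang--Mills connections in dimension five and the double dipole construction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct weak $SU(2)$ Yang--Mills connections of finite energy on the five-dimensional ball which are unbounded on every open set in every gauge. They approximate, in the energy norm, any given smooth Yang--Mills connection on a small ball, in particular the flat one. This answers a question of Martinazzi and Rivi\`ere. The strict dipole inequality used for harmonic maps is not available here. We use instead a pair of opposite dipoles, which forms a saddle point, and we stabilize it by maximizing over deformations of the domain. We also prove, with no stationarity assumption, that $SO(4)$-equivariant weak Yang--Mills connections are smooth outside a closed subset of the axis of zero length. In particular they cannot have a line of singularities.
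\end{abstract}

\section{Introduction}

Above the critical dimension, partial regularity for geometric variational problems rests on a monotonicity formula. That formula holds for critical points which are also stationary with respect to deformations of the domain. Whether the Euler--Lagrange equation by itself gives any regularity is a separate question. For harmonic maps the answer has been known for thirty years to be negative. We show that it is negative for the Yang--Mills equation too, starting from the first supercritical dimension.

\subsection{Dipoles and irregular harmonic maps in dimension $3$}

A dipole is a pair of point singularities of degrees $\pm1$. If a map from $B^3$ into $S^2$ has nonzero gradient at a point, one can insert there a short dipole of length $h$ at a cost strictly below $8\pi h$. This inequality descends from the construction of Brezis and Coron \cite{BC} and is due to Hardt, Lin and Poon \cite{HLP} and to Rivi\`ere \cite{Riv}. It forces singularities on the minimizers of a relaxed energy \cite{BBC}. By iterating it, Rivi\`ere obtained weakly harmonic maps which are singular along a line \cite{Riv0} and others which are discontinuous everywhere \cite{Riv}.

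On a constant background the strict inequality fails, and minimizing sequences collapse onto a segment \cite{BCL}. Ziener \cite{Zie} recently produced a non-constant weakly harmonic map with constant trace by prescribing four singular points together with a symmetry that makes collapse expensive.

\subsection{Weak Yang--Mills connections in dimension $5$}

A \emph{weak connection} on $B\subset\R^5$, in the sense of \cite{PR,CR}, is an $su(2)$-valued $1$-form $A\in L^2$ with $F_A=dA+A\wedge A\in L^2$, whose restriction to almost every level hypersurface is locally gauge equivalent to a form in $L^4$. We refer to \cite{CR} for the class of slicing functions. It is a \emph{weak Yang--Mills connection} if
\begin{equation}\label{YM}
\int_B\langle F_A,d_A\varphi\rangle=0\qquad\text{for all }\varphi\in C^\infty_c(B,\Lambda^1\R^5\otimes su(2)).
\end{equation}
Stationary solutions are smooth outside a closed set of zero length, by the work of Meyer--Rivi\`ere \cite{MeR}, Tao--Tian \cite{TT} and Caniato--Rivi\`ere \cite{CR}. Non-stationary solutions with an isolated singularity appear in \cite{HLW}.

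Martinazzi and Rivi\`ere \cite[Open Problem 5]{MaR} asked whether a weak Yang--Mills connection in dimension $5$ or higher can be everywhere discontinuous. They also found that the harmonic map strategy breaks down. The energy gained by gluing instantons along a short segment is smaller than the cost of closing the dipole, which led them to doubt that relaxed energies could give such examples. Our main result is that these connections exist, and that they accumulate locally at every smooth solution.

\begin{Th}\label{th1}
Let $A_0$ be a smooth $SU(2)$ Yang--Mills connection near $0\in\R^5$. There is a ball $B$ centred at $0$ such that for every $\eps>0$ there is a weak Yang--Mills connection $A$ on $B$ with
\[
\|A-A_0\|_{L^2(B)}+\|F_A-F_{A_0}\|_{L^2(B)}<\eps ,
\]
and such that, for every non-empty open set $O\subset B$ and every $g\in W^{1,2}(O,SU(2))$,
\begin{equation}\label{nowhere}
A^g\notin L^5(O)\qquad\text{and}\qquad F_A\notin L^{5/2}(O).
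\end{equation}
In particular $A$ is everywhere discontinuous in every gauge. If $A_0=0$, then $B$ can be any ball.
\end{Th}

\begin{Rm}
The pull-back of $A$ to $B\times B^{n-5}$ is a finite energy weak solution in dimension $n>5$. By Fubini's theorem it is again unbounded on every open set in every gauge.
\end{Rm}

\subsection{The double dipole}

Write points of $\R^5$ as $y=(x,z)\in\R^4\times\R$. Split the energy as $\Eh+\Ev$, where $\Ev$ collects the components of the curvature containing $dz$. Take two parallel segments of length $1$ in the $z$-direction, and place instantons of scale $\lambda(z)$ along one and anti-instantons along the other. As in Taubes' work \cite{Tau} (see also \cite{WY}), suitably oriented bubbles of opposite sign attract each other. Thus $\Eh$ drops below $16\pi^2$ by a term of order $\int\lambda^4$, while $\Ev$ is of order $\int\lambda'^2$. This is the geometry of a mountain pass. A dense family of such objects should have infinitely many unstable directions.

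We turn the saddle into a minimum. For a small constant $b>0$ we minimize, among connections with these four singular points, the quantity
\begin{equation}\label{idea}
\max_t\big[e^t(\Eh-16\pi^2)+e^{-t}(\Ev-b)\big].
\end{equation}
When \eqref{idea} is negative, the bracket is strictly concave in $t$ and the maximum point is unique. A minimizer is then critical for $e^t\Eh+e^{-t}\Ev$, which is the Yang--Mills energy of the \emph{flat} metric $dx^2+e^{2t}dz^2$. Hence no Lagrange multiplier appears. Moreover, connections which collapse to a flat one cannot reach the lowest values of \eqref{idea}. The role of this fact is analogous to that of the collapse estimate in \cite{Zie}, but no symmetry is imposed. We can therefore localize the stretching and repeat the construction inside a solution already obtained.

To repeat it, we need a point near which \emph{all} minimizers of the previous step have little energy. We find one by a generic perturbation and by unique continuation, the latter in the spirit of the uniqueness argument of Almgren and Lieb \cite{AL}. This gives up a thin boundary layer at each step.

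\subsection{Equivariant connections and open problems}

The double dipole is not rotationally symmetric, and this cannot be avoided. Identify $\R^4$ with the quaternions and consider the $SO(4)$-equivariant connections
\begin{equation}\label{equi}
A=\frac{1-u(r,z)}{2}\,\frac{\Im m(\ov x\,dx)}{|x|^2},\qquad r=|x| .
\end{equation}
Open Problem 6 of \cite{MaR} asks how regular the Yang--Mills connections of this form are, and whether they can be singular along the whole axis. They cannot, in contrast with the axially symmetric harmonic maps of \cite{Riv0}.

\begin{Th}\label{th2}
There is $\eps_0>0$ such that every weak Yang--Mills connection of the form \eqref{equi} on $B^4_1\times(-2,2)$ with energy less than $\eps_0$ is gauge equivalent to a smooth connection near the origin. Consequently, every equivariant weak Yang--Mills connection is smooth, in local gauges, outside a relatively closed subset of the axis of zero $\mathcal H^1$-measure.
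\end{Th}

Neither stationarity nor minimality is assumed. For the related problem of $n$-axially symmetric \emph{minimizers} of the relaxed Dirichlet energy, finiteness of the singular set was recently proved by Dai, Wang and Wang \cite{DWW}.

Our construction leaves two natural points undecided.

\begin{OP}
Can one prescribe the boundary values in Theorem \ref{th1} exactly, or obtain such a connection with finite energy on all of $\R^5$?
\end{OP}

\begin{OP}
Can the support of $d\,\tr(F_A\wedge F_A)$ be the whole ball?
\end{OP}

\section{Preliminaries and notations}

\subsection{Connection forms, gauges and regularity}

We use the conventions of \cite{MaR}. Thus $su(2)=\Im m\,\mathbb H$, $A^g=g^{-1}Ag+g^{-1}dg$ and $YM(A,V)=\int_V|F_A|^2$. An instanton has energy $8\pi^2$, and on $\R^4$ one has $\tr(F\wedge F)=(|P_-F|^2-|P_+F|^2)\,dx^4$, where $P_\pm$ are the projections on self-dual and anti-self-dual forms.

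Connection forms and their curvatures are in $L^2$, and gauge changes are in $W^{1,2}$. By approximation, $F_{A^g}=g^{-1}F_Ag$, and \eqref{YM} extends to compactly supported $\varphi\in W^{1,2}\cap L^\infty$. Hence \eqref{YM} is gauge invariant. We shall use two elementary facts.
\begin{itemize}
\item[(a)] If $A_k\to A$ in $L^2$ and $F_{A_k}$ is bounded in $L^2$, then $F_{A_k}\rightharpoonup F_A$, and \eqref{YM} passes to the limit.
\item[(b)] If $A_k\rightharpoonup A$ and $A_k^{g_k}$ is bounded in $L^2$, then $g_k$ is bounded in $W^{1,2}$. Along a subsequence $g_k\to g$ weakly and a.e., and $A_k^{g_k}\rightharpoonup A^g$.
\end{itemize}
We set
\[
d_V(A,A')=\inf_g\|A^g-A'\|_{L^2(V)},\qquad \cN(A;y,r)=r^{-3}\,d_{B_r(y)}(A,0)^2 .
\]
By (b) the infimum is attained. The scale invariant quantity $\cN$ measures how far $A$ is from being flat. By H\"older's inequality,
\begin{equation}\label{holder}
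\cN(A;y,r)\le C\|A^g\|^2_{L^5(B_r(y))}\qquad\text{for every }g .
\end{equation}

We need the following known result.

\begin{ThA}
There is $\eps>0$ such that a weak Yang--Mills connection on a ball $B\subset\R^5$ satisfying $\sup_{y,r}r^{-1}YM(A,B_r(y)\cap B)<\eps$ is gauge equivalent to a smooth connection on the concentric ball of half the radius.
\end{ThA}

This is the Coulomb gauge theorem \cite[Theorem 1.2]{CR} combined with \cite[Section 4]{MeR}. In the $\eps$-regularity theorem of \cite{CR}, stationarity serves only to produce the above Morrey bound. In a Coulomb gauge the equation is an analytic elliptic system, so $|F_A|^2$ is real analytic on the smaller ball.

\subsection{Prescribed singularities and limit states}

Let $U=B_3\subset\R^5$. After a dilation and a smooth gauge change, $A_0$ is defined on $\ov U$, is in radial gauge about $0$, and $\|F_{A_0}\|_\infty$ is as small as Lemma \ref{Lbase} requires. We shall prove Theorem \ref{th1} with $B=B_1$.

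Let $\Gamma\subset B_1$ be a finite set with integer \emph{charges} $d_p$, $p\in\Gamma$. We denote by $\cA(\Gamma)$ the set of smooth connections of finite energy on $SU(2)$-bundles over $\ov U\setminus\Gamma$ which are isomorphic to $A_0$ over $\ov U\setminus B_2$ and satisfy $\int_{\p B_r(p)}\tr(F\wedge F)=8\pi^2d_p$ for small $r$. Our constructions will produce connections which, away from $\Gamma$, are only locally bounded with curvature in $L^2$. These can be mollified, with convergence of the connection and of the curvature in $L^2$, and we do so without further comment.

Let $V\subset U$ be convex and $A\in\cA(\Gamma)$. The radial gauge centred at $q\in V\setminus\Gamma$ is defined outside finitely many segments. In it, $|A(y)|\le C\,\mathrm{diam}(V)\int_0^1|F_A|(ty+(1-t)q)\,dt$. Squaring and integrating over $(y,q)\in V\times V$, we find a centre $q$ for which $A\in L^2(V)$ and
\begin{equation}\label{poinc}
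d_V(A,0)\le C\,\mathrm{diam}(V)\,\|F_A\|_{L^2(V)} .
\end{equation}
Segments have zero capacity. Hence $F_A=dA+A\wedge A$ in the sense of distributions, and any two such gauges differ by a $W^{1,2}$ map. In this way we regard $A$ as a gauge class of $L^2$ forms on $U$.

\begin{Lma}\label{Lcomp}
Every sequence $A_k\in\cA(\Gamma_k)$ of bounded energy has a subsequence which converges for $d_U$. The limit is a weak connection.
\end{Lma}

Compactness results of this type go back to \cite{PR}. A proof of the version we need is given in the appendix.

We must keep track of the energy lost in the limit, for several metrics at once. Let $F\otimes F$ be the gauge invariant non-negative tensor with entries $\langle F_{ij},F_{kl}\rangle$. A \emph{state} is a pair $X=(A,m)$, where $A$ is a gauge class and $m$ is a tensor-valued measure on $\ov U$, such that for some $A_k\in\cA(\Gamma)$
\[
d_U(A_k,A)\to0,\qquad F_{A_k}\otimes F_{A_k}\,dy\rightharpoonup m .
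\]
We write $\cX(\Gamma)$ for the set of states, with the topology of these two convergences. By (a), the \emph{defect} $\nu=m-F_A\otimes F_A\,dy$ is non-negative.

For a metric $\gamma$, let $|\omega|^2_\gamma\,dy$ be the energy density of a $2$-form $\omega$, volume element included. It is linear in $\omega\otimes\omega$, so it associates a scalar measure $|m|_\gamma$ with $m$. We drop the subscript for the Euclidean metric $\gamma_0$. By Lemma \ref{Lcomp} and a diagonal argument, the sets $\{X\in\cX(\Gamma):|m|(\ov U)\le C\}$ are compact. Two states \emph{agree} on an open set if their measures coincide there and their connections are gauge equivalent there.

\begin{Lma}\label{Lvar}
If $(A,m)\in\cX(\Gamma)$ and $\varphi$ is a smooth $1$-form with compact support in $B_2$, then $\cX(\Gamma)$ contains the state with connection $A+\varphi$ and the same defect $\nu$.
\end{Lma}

\begin{proof}
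Choose gauges in which $A_k\to A$ in $L^2$. Then $F_{A_k+\varphi}-F_{A_k}=d_{A_k}\varphi+\varphi\wedge\varphi$ converges strongly in $L^2$, so the defect is unchanged. On the bundle of $A_k$, the form $\varphi$ is a bounded section with covariant derivative in $L^2$. It is therefore a bounded a.e.\ limit of smooth sections $\varphi_j$ with compact support in $B_2\setminus\Gamma$ such that $d_{A_k}\varphi_j\to d_{A_k}\varphi$ in $L^2$. The connections $A_k+\varphi_j$ belong to $\cA(\Gamma)$, and a diagonal sequence has the required limit.
\end{proof}

In what follows $r'$ always means $\frac{21}{20}r$. Radii are chosen so that the corresponding spheres carry no mass of $m$, which excludes only countably many values.

\begin{Lma}\label{Lsurg}
Let $X\in\cX(\Gamma)$ and let $B_r\subset B_{r'}\Subset B_2$ be concentric balls. Assume that $\ov B_{r'}\setminus B_r$ does not meet $\Gamma$ and that the total charge in $B_r$ is zero. Put $\Delta=|m|(B_{r'}\setminus B_r)$. Then there is $X'=(A',m')\in\cX(\Gamma\setminus B_r)$ which agrees with $X$ outside $\ov B_{r'}$ and satisfies $|m'|(\ov B_{r'})\le22\Delta$.

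There is a universal $\eps_1>0$ such that, if $\Delta\le\eps_1r$, one can take $X'$ to be a limit of connections which are flat on $B_{r/2}$, with
\begin{equation}\label{fill}
|m'|(\ov B_{r'})\le9.4\,\Delta .
\end{equation}
\end{Lma}

\begin{proof}
Let $A_k$ approximate $X$. Choose $r_k\in(r,r')$ such that the restriction of $A_k$ to $\p B_{r_k}$ has energy $e_k\le20\Delta/r+o(1)$. The bundle over this sphere is trivial. After rescaling, the restriction is therefore a smooth form $a$ on $S^4$. Let $\pi(y)=y/|y|$. The energy of $f(|y|)\,\pi^*a$ on the unit ball is
\[
\int_0^1\Big(f'^2\varrho^2\|a\|_{L^2}^2+\|f\,da+f^2a\wedge a\|^2_{L^2}\Big)\,d\varrho .
\]
If $f=0$ near $0$ and $f=1$ outside a small enough interval, this is arbitrarily close to $e_k$. Replacing $A_k$ in $B_{r_k}$ by this extension thus costs at most $r_ke_k+o(1)\le21\Delta+o(1)$. The remaining part of the shell contributes at most $\Delta+o(1)$, and the first claim follows from Lemma \ref{Lcomp}.

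If $e_k$ is small, Uhlenbeck's theorem \cite{Uh} on $S^4$ allows us to assume $d^*a=0$ and $\|a\|^2_{W^{1,2}}\le Ce_k$. The first eigenvalue on coexact $1$-forms of $S^4$ is $6$, so $6\|a\|^2_{L^2}\le\|da\|_{L^2}^2\le(1+C\sqrt{e_k})\,e_k$. With $f=(2\varrho-1)_+$ the energy is at most
\[
\Big(\frac7{36}+\frac16+C\sqrt{e_k}\Big)e_k\le\frac25\,e_k .
\]
The cost is now at most $8.4\,\Delta+o(1)$, which gives \eqref{fill}.
\end{proof}

\begin{Lma}\label{Lbase}
If $\|F_{A_0}\|_\infty$ is small, then $YM(A,U)\ge YM(A_0,U)+c\,d_U(A,A_0)^2$ for all $A\in\cA(\emptyset)$, with $c>0$.
\end{Lma}

\begin{proof}
Extend the trivialization in which $A=A_0$ outside $B_2$ inwards, by radial parallel transport. Then $a=A-A_0$ has no radial component, vanishes outside $B_2$, and satisfies $|a|+|y||\nabla a|=O(1/|y|)$. Its radial Lie derivative is the contraction of $F_A-F_{A_0}$ with $\p_r$. Hardy's inequality gives $\|a\|_{L^2}\le C\|F_A-F_{A_0}\|_{L^2}$. Since $A_0$ is Yang--Mills,
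\[
YM(A,U)-YM(A_0,U)=\|F_A-F_{A_0}\|^2_{L^2}+2\int_U\langle F_{A_0},a\wedge a\rangle ,
\]
and the last term can be absorbed.
\end{proof}

\section{The double dipole}\label{Sdip}

Let $e=(1,0,0,0)$, let $\cC=B^4_2\times(-1,2)$, and let $\Gamma_*$ consist of the four points $(\pm e,0)$ and $(\pm e,1)$. The points $(e,0)$ and $(-e,1)$ carry one of the charges $\pm1$, and the other two points carry the opposite charge.

\begin{Lma}\label{Ltest}
For every $b>0$ there is a smooth connection $A_*$ over $\R^5\setminus\Gamma_*$ with these charges, trivial outside a ball, such that $\Eh(A_*)<16\pi^2$ and $\Ev(A_*)\le b/2$.
\end{Lma}

The computation is postponed to the appendix. The next lemma says that these two inequalities cannot hold, with a fixed margin, close to a flat connection.

\begin{Lma}\label{Lcoll}
There is $b>0$ with the following property. For every $p>0$ there is $c>0$ such that every smooth connection $A$ over $\cC\setminus\Gamma_*$ with the above charges and with
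\[
\Eh(A,\cC)\le16\pi^2-p,\qquad\Ev(A,\cC)\le2b
\]
satisfies $d_\cC(A,0)\ge c$.
\end{Lma}

\begin{proof}
For $0<\varrho<1$ and $\zeta(x)=(1-|x-e|)_+$ put
\[
Q(z,\varrho)=\frac1{8\pi^2}\int_{B^4_\varrho(e)\times\{z\}}\tr(F\wedge F),\qquad
q(z)=\int_0^1Q(z,\varrho)\,d\varrho=\frac1{8\pi^2}\int_{B_2^4\times\{z\}}\zeta\,\tr(F\wedge F).
\]
The form $\tr(F\wedge F)$ is integrable, and it is closed away from $\Gamma_*$. By Stokes' theorem,
\[
q'=\pm(\delta_0-\delta_1)+\sigma,\qquad\int_{-1}^2|\sigma|\,dz\le C\sqrt{\Eh\Ev}\le\frac14 ,
\]
where the last inequality fixes $b$. Hence $|q|\ge1/4$ a.e.\ on at least one of the intervals $(-1,0)$ and $(0,1)$.

Suppose that the lemma fails. Then there are $A_k$ satisfying the hypotheses and tending to $0$ in $L^2(\cC)$. We claim that $\mathrm{dist}(Q_k,\Z)\to0$ in measure with respect to $(z,\varrho)$. Modulo $\Z$, $Q_k$ is the Chern--Simons invariant of the restriction of $A_k$ to the sphere $\p B^4_\varrho(e)\times\{z\}$. By Fubini's theorem and Chebyshev's inequality, it suffices to treat a sequence of connections on $S^3$ which tend to $0$ in $L^2$ and have curvature bounded in $L^2$. By \cite{Uh}, a subsequence converges weakly in $W^{1,2}$ after gauge changes, and by (b) the limit is flat. The Chern--Simons functional is weakly continuous on $W^{1,2}(S^3)$ and takes integer values on flat connections. This proves the claim.

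Let $8\pi^2\epsilon_k(z)$ be the horizontal energy of $A_k$ on $B^4_1(e)\times\{z\}$, so that $|Q_k|\le\epsilon_k$. Fix $\eta\in(0,1)$. If $\epsilon_k(z)\le1-\eta$, then $\mathrm{dist}(Q_k,\Z)\ge\eta|Q_k|$. If moreover $|q_k(z)|\ge1/4$, we get $\int_0^1\mathrm{dist}(Q_k,\Z)\,d\varrho\ge\eta/4$. By the claim, the measure of the set of such $z$ tends to zero. Therefore $\liminf\int\epsilon_k\,dz\ge1$. The same holds on the disjoint ball $B_1^4(-e)$. So $\liminf\Eh(A_k,\cC)\ge16\pi^2$, a contradiction.
\end{proof}

We now cut off the stretching $(x,z)\mapsto(x,e^tz)$.

\begin{Lma}\label{Lflow}
For all $\sigma,R_0>0$ there is a smooth compactly supported vector field $V$ on $\R^5$, equal to $z\p_z$ on $B_{R_0}$, whose flow $\phi_t$ satisfies
\begin{equation}\label{second}
\p_t^2\,|\omega|^2_{\phi_t^*\gamma_0}\le(1+\sigma)\,|\omega|^2_{\phi_t^*\gamma_0}
\end{equation}
at every point, for all $t$ and all $2$-forms $\omega$.
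\end{Lma}

\begin{proof}
Take $V=\chi\,z\p_z$, where $0\le\chi\le1$ is a slowly varying cut-off in $\log|y|$ with $|y||\nabla\chi|+|y|^2|\nabla^2\chi|\le\eta$. By the group property it suffices to check \eqref{second} at $t=0$. The $2$-jet of $t\mapsto D\phi_t(y)$ at $t=0$ differs by $O(\eta)$ from that of $\mathrm{diag}(1,1,1,1,e^{\chi(y)t})$. For the latter the density is $e^{\chi t}|\omega_{\rm hor}|^2+e^{-\chi t}|\omega_{\rm ver}|^2$, whose second derivative at $0$ is $\chi^2|\omega|^2$. Take $\eta$ small.
\end{proof}

We fix the following universal objects, in this order.
\begin{itemize}
\item[i)] $b$ is given by Lemma \ref{Lcoll} and $A_*$ by Lemma \ref{Ltest}. We set $\psi(t)=16\pi^2e^t+be^{-t}$. Then there is $\delta>0$ with
\begin{equation}\label{gain}
e^t\Eh(A_*)+e^{-t}\Ev(A_*)\le\psi(t)-4\delta\qquad\text{for all }t .
\end{equation}
\item[ii)] $S>0$ satisfies $be^{-S}\le\delta$ and $16\pi^2e^{-2S}\le b$. Lemma \ref{Lcoll} with $p=\delta e^{-S}$ gives $c_0>0$ such that, for $A$ as in that lemma,
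\begin{equation}\label{nonflat}
e^t\Eh(A,\cC)+e^{-t}\Ev(A,\cC)\le\psi(t)-2\delta\ \text{ for }t=\pm S\quad\Longrightarrow\quad d_\cC(A,0)\ge c_0 .
\end{equation}
\item[iii)] With $M=\max_{[-S,S]}\psi$, we set $w_0=\min\{1/100,\ \delta/(4M)\}$ and $\sigma=\delta/(2M)$.
\item[iv)] $R_0$ is such that $B_{e^{-S}R_0}$ contains $\ov\cC$ and the support of $A_*$. The flow $\phi_t$ is given by Lemma \ref{Lflow}, and $R$ is such that $V$ is supported in $B_R$.
\end{itemize}

\section{Double dipole insertion and proof of Theorem \ref{th1}}

\subsection{The min-max functional}

A \emph{problem} consists of the following data:
\begin{itemize}
\item a charged set $\Gamma\subset B_1$ with $\cA(\Gamma)\ne\emptyset$;
\item a compact box $I\subset\R^N$, $N\ge0$, and a smooth function $\Psi$ on $I$;
\item a smooth family $(\Phi_s)_{s\in I}$ of diffeomorphisms equal to the identity outside a compact subset of $B_1$, which defines the flat metrics $\gamma_s=\Phi_s^*\gamma_0$;
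\item a continuous function $w$ on $\ov U$ with $0\le w<w_0$;
\item a radius $\rho\in(1,2]$ and a $d_U$-continuous functional $H\ge0$ which depends only on the gauge class of the connection on $U\setminus\ov B_\rho$.
\end{itemize}
For $X=(A,m)\in\cX(\Gamma)$ we set
\[
\mu=F_A\otimes F_A\,dy+(1-w)\nu=(1-w)m+w\,F_A\otimes F_A\,dy,
\]
so that $(1-w_0)m\le\mu\le m$, and
\[
f_X(s)=|\mu|_{\gamma_s}(\ov U)-\Psi(s),\qquad G(X)=\max_{s\in I}f_X(s)+H(A).
\]
The problem is to minimize $G$ on $\cX(\Gamma)$. The terms $w$ and $H$ do not affect the equation in $B_\rho$. They will be used only to select among minimizers.

A problem is \emph{regular} if, for every minimizer $X$, the function $f_X$ has a unique maximum point $s(X)$ and its Hessian there is negative definite. We allow $s(X)\in\p I$. For a regular problem we put
\[
\tilde A_X=(\Phi_{s(X)})_*A,\qquad e(X)=|\mu|_{\gamma_{s(X)}}(\ov U)\ge YM(\tilde A_X,U).
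\]
Let $\cU$ be an open subset of $\{\text{gauge classes}\}\times\R$. A problem is \emph{of class $\cU$} if it is regular and $(\tilde A_X,e(X))\in\cU$ for every minimizer $X$.

Pushing all the data and all the states forward by one of the maps $\Phi_{s}$ gives an equivalent problem, with the same $\tilde A_X$ and $e(X)$. So we may always assume that $\Phi_{s}$ is the identity for one chosen value of $s$.

\begin{Lma}\label{Lstab}
Every minimizing sequence has a subsequence $X_n$ which converges to a minimizer $X$, with $\mu_n\rightharpoonup\mu$. A problem of class $\cU$ remains of class $\cU$ when $w$ and $\Psi$ are changed slightly in $C^0$ and $C^2$ respectively.
\end{Lma}

\begin{proof}
Since $G\ge c|m|(\ov U)-C$, we may assume $X_n\to X$ and $\mu_n\rightharpoonup\mu^\infty$. By (a), $\mu^\infty\ge\mu$. Hence $G(X)\le\lim G(X_n)$, with strict inequality unless $\mu^\infty=\mu$. This proves the first claim, and shows that $f_{X_n}\to f_X$ in $C^2(I)$.

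As the size of the perturbation tends to zero, minimizers of the perturbed problems form a minimizing sequence for $G$. Their functions $f$ then converge in $C^2$, along a subsequence, to $f_X$ for a minimizer $X$. A unique maximum point with negative definite Hessian is stable under $C^2$-small changes. Therefore $s$, $\tilde A$ and $e$ converge as well.
\end{proof}

We shall use minimality in the following form. Let $X$ be a minimizer, let $X'\in\cX(\Gamma)$ agree with $X$ outside a closed ball $\ov B\subset B_\rho$, and let $s'$ be a maximum point of $f_{X'}$. Then
\begin{equation}\label{compare}
f_X(s)\le f_{X'}(s')\quad\text{for all }s\in I;\qquad\text{in particular}\quad|\mu|_{\gamma_{s'}}(\ov B)\le|\mu'|_{\gamma_{s'}}(\ov B).
\end{equation}

\begin{Lma}\label{Lreg}
Let $X$ be a minimizer of a regular problem. Then $\tilde A_X$ is a weak Yang--Mills connection on $B_\rho$. Moreover $|F_{\tilde A_X}|^2$ is real analytic outside a relatively closed subset of $B_\rho$ of finite $\mathcal H^1$-measure.
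\end{Lma}

\begin{proof}
Assume that $\Phi_{s(X)}$ is the identity. Let $\varphi$ have compact support in $B_\rho$, and let $X_\tau$ be the state given by Lemma \ref{Lvar} for $\tau\varphi$. The function $f_{X_\tau}(s)$ is smooth in $(\tau,s)$, and at $\tau=0$ it has a unique maximum point. Therefore $G(X_\tau)$ is differentiable at $\tau=0$, with derivative $2\int\langle F_A,d_A\varphi\rangle$. This proves \eqref{YM}.

Now consider a small ball $B_{r'}\Subset B_\rho\setminus\Gamma$, and write $\mathfrak m(\varrho)=|m|(B_\varrho)$ for concentric balls. Assume $\mathfrak m(r')\le\eps_1r$, and let $X'$ satisfy \eqref{fill}. Then $f_{X'}-f_X=O(r)$ uniformly. So for small $r$ the point $s'$ is close to $s(X)$, and the densities for $\gamma_{s'}$ and $\gamma_0$ differ by a factor at most $1.01$. By \eqref{compare},
\[
\mathfrak m(r')\le\frac{1.01^2}{0.99}\cdot9.4\,\big(\mathfrak m(r')-\mathfrak m(r)\big)\le10\big(\mathfrak m(r')-\mathfrak m(r)\big).
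\]
Hence
\begin{equation}\label{decay}
\mathfrak m(r)\le\frac9{10}\,\mathfrak m(r')\le\Big(\frac r{r'}\Big)^2\mathfrak m(r') .
\end{equation}
The smallness assumption is inherited by the next radius, so we can iterate.

Let $\Sigma$ be the union of $\Gamma$ and the set of $y\in B_\rho$ with $\liminf_{r\to0}r^{-1}|m|(B_r(y))\ge\eps_1/10$. By Vitali's covering lemma, $\mathcal H^1(\Sigma)<\infty$. If $y\notin\Sigma$, then \eqref{decay} gives $|m|(B_r(y_1))\le Cr^2$ for all $y_1$ near $y$ and all small $r$. Thus $\Sigma$ is relatively closed, and Theorem A applies near $y$.
\end{proof}

\subsection{Selection of minimizers}

\begin{Lma}\label{Lsel}
If there is a problem of class $\cU$, then there is one for which all minimizers have the same parameter $s(X)=s_*$ and the same measure $|m|_{\gamma_{s_*}}$ on $B_1$.
\end{Lma}

\begin{proof}
Let $(\chi_j)$ be dense among the continuous functions $\ov U\to[0,1]$. For $c=(c',c_1,c_2,\dots)\in(0,1)^N\times(0,1)^{\mathbb N}$ replace $\Psi$ and $w$ by
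\[
\Psi(s)+\eta\,c'\cdot s\qquad\text{and}\qquad w+\eta\sum_{j\ge1}2^{-j}c_j\chi_j .
\]
For small $\eta$ all these problems are of class $\cU$, by Lemma \ref{Lstab}. Call $G_c$ their functionals. The value $v(c)=\min G_c$ is continuous for the product topology and Lipschitz in each coordinate. By Fubini's theorem there is a point $c$ at which all its partial derivatives exist.

Let $X$ be any minimizer of $G_c$. As a function of the parameters, $G_{(\cdot)}(X)$ lies above $v$ and touches it at $c$. It has partial derivatives at $c$, because $s(X)$ is unique. Therefore
\[
\p_{c'}v=-\eta\,s(X),\qquad\p_{c_j}v=-\eta\,2^{-j}\int\chi_j\,d|\nu|_{\gamma_{s(X)}} .
\]
So $s(X)=s_*$ and $|\nu|_{\gamma_{s_*}}$ do not depend on $X$.

Fix one minimizer $(A_1,m_1)$ and a radius $\rho_1\in(1,\rho)$. Let $D=B_\rho\setminus\ov B_{\rho_1}$. Replace $H$ by $H+d_D(\cdot,A_1)^2$ and $\rho$ by $\rho_1$. The minimizers of the new problem are exactly the minimizers $X$ of $G_c$ whose connection is gauge equivalent to $A_1$ on $D$. In particular the new problem is of class $\cU$.

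Apply Lemma \ref{Lreg}, for $G_c$, to two such minimizers. The two functions $|F_{\tilde A_X}|^2$ agree on $D$. Both are real analytic on the complement in $B_\rho$ of a relatively closed set of finite length. This complement is connected, so they agree a.e.\ in $B_\rho$. Adding the common defect gives the claim.
\end{proof}

\subsection{The insertion}

\begin{Lma}\label{Lins}
There is a universal $c_*>0$ with the following property. Suppose that there is a problem of class $\cU$, and let $O\subset B_1$ be open and non-empty. Then there are $r_O>0$ and a compact set $K$, with $B_{r_O}(y)\subset O$ for all $y\in K$, such that there is a problem of class
\[
\cU\cap\Big\{(A,e):\ \max_{y\in K}\cN(A;y,r_O)>c_*\Big\} .
\]
\end{Lma}

\begin{proof}
We start from the problem given by Lemma \ref{Lsel}, and assume that $\Phi_{s_*}$ is the identity. Choose a point of $O\setminus\Gamma$ at which the common measure $|m|$ satisfies
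\begin{equation}\label{dens}
\lim_{r\to0}r^{-1}|m|(\ov B_r)=0 .
\end{equation}
Almost every point will do. To simplify the notation we take it as the centre of our coordinates. For small $h>0$ let $Z_h=B_{Rh}$ and $\phi^h_t(y)=h\phi_t(y/h)$. Keep $w$, $\rho$ and $H$, and define a new problem, with functional $G_h$, by the data
\[
\Gamma\cup h\Gamma_*,\qquad I\times[-S,S],\qquad\Phi_s\circ\phi_t^h,\qquad\Psi(s)+h\psi(t) .
\]
Its metrics $\gamma_{s,t}$ equal $\gamma_s$ outside $Z_h$. They are uniformly comparable to $\gamma_0$, and the $t$-derivatives of their densities are bounded uniformly in $h$.

We use one competitor throughout. If $r\ge2Rh$ and $\Delta\le\eps_1r$, we apply \eqref{fill} and then put the rescaled connection $A_*(\cdot/h)$ in the flat ball $B_{r/2}$. We call this \emph{refilling at radius $r$}. It produces a state in $\cX(\Gamma\cup h\Gamma_*)$.

We show that the new problem has the required properties for small $h$. It suffices to take any sequence $h\to0$ and minimizers $X_h=(A_h,m_h)$ of $G_h$, and to verify the properties along a subsequence.

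\medskip
\noindent\emph{Step 1: convergence to a minimizer of $G$.}
By \eqref{dens} we can refill a minimizer of $G$ at any small radius. Hence
\begin{equation}\label{upper}
\limsup_{h\to0}G_h(X_h)\le\min G .
\end{equation}
In particular the masses of $m_h$ are bounded. The number of disjoint shells $B_{r'}\setminus B_r$ between the radii $2Rh$ and $\sqrt h$ tends to infinity. So one of them, of inner radius $r_h$, has mass $o(1)$. The first part of Lemma \ref{Lsurg} gives $Y_h\in\cX(\Gamma)$ which agrees with $X_h$ outside $\ov B_{r_h'}$ and has mass $o(1)$ in this ball. Evaluating $f_{X_h}$ at $(s,0)$, where $s$ maximizes $f_{Y_h}$, we obtain
\[
G_h(X_h)\ge G(Y_h)+c\,|m_h|(\ov B_{r_h'})-o(1).
\]
By \eqref{upper}, $Y_h$ is a minimizing sequence for $G$ and $|m_h|(\ov B_{r_h'})\to0$. Lemma \ref{Lstab} now gives a minimizer $X=(A,m)$ of $G$ such that, along a subsequence,
\begin{equation}\label{conv}
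\mu_h\rightharpoonup\mu,\qquad f_{X_h}(s,t)\to f_X(s)\ \text{ in }C^2(I\times[-S,S]),\qquad d_U(A_h,A)\to0 .
\end{equation}
For the last assertion, note that every $d_U$-limit of $A_h$ is gauge equivalent to $A$ outside each ball centred at $0$, and hence on $U$ by (b).

\medskip
\noindent\emph{Step 2: the energy in $Z_h$.}
By \eqref{dens} and \eqref{conv} we can fix a small $r_0$ such that $|m_h|(B_{2r_0})\le\eps_1r_0/3$ for small $h$. Put $\mathfrak m(r)=|m_h|(B_r\setminus Z_h)$. Suppose that $2Rh\le r<r'\le2r_0$ and $\mathfrak m(r')\le\eps_1r$. Let $X'$ be obtained by refilling $X_h$ at radius $r$, and let $(s',t')$ maximize $f_{X'}$.

We have $f_{X'}(s,t)-f_X(s)=O(r_0)+o(1)$ uniformly. So $s'$ is as close to $s_*$ as we wish, if $r_0$ was chosen small enough. The inserted copy of $A_*$ has energy $O(h)$. The argument leading to \eqref{decay} therefore gives
\[
\mathfrak m(r)\le\frac9{10}\,\mathfrak m(r')+Ch .
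\]
We iterate this along a geometric sequence of radii starting in $(r_0,2r_0)$, and find
\[
\mathfrak m(r)\le\frac{\eps_1r^2}{3r_0}+10Ch .
\]
This bound keeps the smallness assumption valid as long as $r\ge C'h$, for a suitable $C'\ge2R$. In particular $\mathfrak m(r)=O(h)$ for $C'h\le r\le\sqrt h$. The number of shells in this range tends to infinity, so one of them has mass $\Delta=o(h)$.

Refill $X_h$ at that shell. This time $f_{X'}\to f_X$ uniformly, so $s'\to s_*$. Use the first inequality of \eqref{compare} at the point $(s',t)$, and cancel the terms that come from outside the ball. By \eqref{gain}, uniformly for $t\in[-S,S]$,
\[
|\mu_h|_{\gamma_{s',t}}(\ov Z_h)-h\psi(t)\le h\big(e^{t'}\Eh(A_*)+e^{-t'}\Ev(A_*)-\psi(t')\big)+o(h)\le-4\delta h+o(h).
\]
Since $m_h\le(1-w_0)^{-1}\mu_h$, the choice of $w_0$ gives, for small $h$,
\begin{equation}\label{key}
|m_h|_{\gamma_{s_*,t}}(\ov Z_h)\le h\big(\psi(t)-3\delta\big)\qquad\text{for all }t\in[-S,S].
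\end{equation}

\medskip
\noindent\emph{Step 3: regularity of the new problem.}
After dilating $Z_h$ to $B_R$, the metric $\gamma_s$ is $C^2$-close to $\gamma_0$ when $s$ is close to $s_*$, uniformly in $h$. So there is a convex neighbourhood $I'$ of $s_*$ in $I$, independent of $h$, such that for $s\in I'$:
\begin{itemize}
\item inequality \eqref{key} holds for $\gamma_{s,t}$, with $2\delta$ in place of $3\delta$;
\item inequality \eqref{second} holds for $\gamma_{s,t}$ and $|t|\le S$, with $2\sigma$ in place of $\sigma$;
\item $\p_s^2f_X\le-c$ for some $c>0$.
\end{itemize}
Since $\psi''=\psi$, on $I'\times[-S,S]$ we have
\[
\p_t^2f_{X_h}\le h\big[(1+2\sigma)(\psi-2\delta)-\psi\big]\le-\delta h .
\]
Moreover $\p_s\p_tf_{X_h}=O(h)$ by \eqref{key}, and $\p_s^2f_{X_h}\le-c/2$ by \eqref{conv}. For small $h$ the Hessian of $f_{X_h}$ is thus negative definite on $I'\times[-S,S]$. By \eqref{conv}, the $s$-component of any maximum point tends to $s_*$. Hence the maximum point $(s_h,t_h)$ is unique, and the problem is regular.

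By \eqref{conv} and \eqref{key}, $e(X_h)\to e(X)$. The maps $\phi_{t}^h$ are uniformly bi-Lipschitz and move only points of $Z_h$, so $d_U(\tilde A_{X_h},\tilde A_X)\to0$. Thus $(\tilde A_{X_h},e(X_h))\in\cU$ for small $h$.

\medskip
\noindent\emph{Step 4: the solution is not flat at scale $h$.}
On $h\cC$ we have $\gamma_{s_*,t}=dx^2+e^{2t}dz^2$. By \eqref{key}, the connections approximating $X_h$ eventually satisfy the hypothesis of \eqref{nonflat}, after dilation by $1/h$. Passing to the limit,
\[
d_{h\cC}(A_h,0)^2\ge c_0^2h^3 .
\]
On $h\cC$ the map $\Phi_{s_h}\circ\phi^h_{t_h}$ is bi-Lipschitz with a universal constant. Its image lies in a ball $B_{Lh}(y_h)$, with $L$ universal and $y_h\to0$. Hence $\cN(\tilde A_{X_h};y_h,Lh)>c_*$ for a universal $c_*>0$. We take for $K$ a small closed ball centred at $0$, and $r_O=Lh$ with $h$ small.
\end{proof}

\medskip
\noindent\textbf{Proof of Theorem \ref{th1} (completed).}
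Fix $\eta>0$ and let
\[
\cU_0=\big\{(A,e):\ d_U(A,A_0)<\eta,\ \ e<YM(A_0,U)+\eta\big\}.
\]
Consider the problem with $\Gamma=\emptyset$, $N=0$, $\Phi=\mathrm{id}$, $\Psi=0$, $w=0$, $H=0$ and $\rho=2$. It is of class $\cU_0$, by Lemma \ref{Lbase}.

Let $O_1,O_2,\dots$ be a countable base of balls for the topology of $B_1$. Apply Lemma \ref{Lins} successively to these balls, obtaining sets $K_j$ and radii $r_j$. At the $n$-th step choose a minimizer $X_n$ and put $A_n=\tilde A_{X_n}$. By Lemma \ref{Lreg}, $A_n$ is a weak Yang--Mills connection on $B_1$, and
\[
d_U(A_n,A_0)<\eta,\qquad YM(A_n,U)<YM(A_0,U)+\eta,\qquad\max_{y\in K_j}\cN(A_n;y,r_j)>c_*\quad(j\le n).
\]
The $A_n$ are limits of connections in classes $\cA(\Gamma)$ with uniformly bounded energy, because $m\le2\mu$. By Lemma \ref{Lcomp} and a diagonal argument, a subsequence converges for $d_U$ to a weak connection $A$. By (a), $A$ solves \eqref{YM} on $B_1$. The above inequalities hold for $A$ in non-strict form, now for all $j$.

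Every non-empty open set $O\subset B_1$ therefore contains arbitrarily small balls on which $\cN(A;\cdot,\cdot)\ge c_*$. By \eqref{holder} and the absolute continuity of the integral, $A^g\notin L^5(O)$ for every $g$. If $F_A$ were in $L^{5/2}(O)$, then H\"older's inequality and Theorem A would make $A$ smooth in some gauge on a ball in $O$. We have just excluded this, so \eqref{nowhere} is proved.

Finally let $\eta\to0$. In suitable gauges $A\to A_0$ in $L^2(U)$, so $F_A\rightharpoonup F_{A_0}$. Since $\limsup YM(A,U)\le YM(A_0,U)$, the convergence of the curvatures is strong. \hfill$\square$

\section{Proof of Theorem \ref{th2}}

For a connection of the form \eqref{equi},
\[
YM(A)=3\pi^2\int\Big(|\nabla u|^2+\frac{(1-u^2)^2}{r^2}\Big)\,r\,dr\,dz .
\]
For $r>0$ the function $u$ is a smooth solution of
\begin{equation}\label{ueq}
\Delta_3u+\frac{2u(1-u^2)}{r^2}=0,\qquad\text{where }\ \Delta_k=\p_r^2+\frac{k-2}r\,\p_r+\p_z^2 .
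\end{equation}
The gauge change $x/|x|$, followed by the reflection $x\mapsto\ov x$, replaces $u$ by $-u$. The operator $\Delta_7$ is the Laplacian of $\R^6\times\R$ acting on functions of $(r,z)$, and
\begin{equation}\label{seven}
\Delta_3(r^2v)-4v=r^2\Delta_7v .
\end{equation}
We sweep the solution with a family of subsolutions on the spindle
\[
D=\{0<r<\ell(z)\},\qquad\ell(z)=\kappa(1-z^2),\qquad|z|<1 .
\]
A domain of this shape is also used, with a linear barrier, in \cite{DWW}.

\begin{Lma}\label{Lbar}
Let $\kappa$ be small, $\theta=\kappa^2/64$ and $\Lambda_0=\sqrt{1-z^2}$. For every $\tau>0$ the function
\[
u_\tau=\frac{r^2-\Lambda}{r^2+\Lambda},\qquad\Lambda=\frac{\Lambda_0}\tau+P,\qquad P=\theta\,\frac{r^4}{\ell^2}\Big(2-\frac r\ell\Big),
\]
satisfies $\Delta_3u_\tau+2u_\tau(1-u_\tau^2)/r^2\ge0$ in $D$.
\end{Lma}

\begin{proof}
A direct computation shows that the left-hand side equals $(1-u_\tau^2)/(2\Lambda)$ times
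\[
-\Lambda_{rr}+\frac3r\Lambda_r-\Lambda_{zz}-4(1-u_\tau)\frac{\Lambda_r}r+(1-u_\tau)\frac{|\nabla\Lambda|^2}\Lambda .
\]
In $D$ we have $0\le1-u_\tau\le2\Lambda/r^2$, $\ 0\le\Lambda_r\le8\theta r^3/\ell^2$ and $0\le P\le2\theta r^4/\ell^2$. Furthermore
\[
-P_{rr}+\frac3rP_r=\frac{5\theta r^3}{\ell^3},\qquad|P_{zz}|\le\frac{C\kappa^2\theta r^4}{\ell^4},\qquad-\Lambda_0''=\frac{\kappa^2\Lambda_0}{\ell^2} .
\]
The expression is therefore at least
\[
\frac{\Lambda_0}{\tau\ell^2}\,(\kappa^2-64\theta)+\frac{\theta r^3}{\ell^3}\,(5-C\kappa^2-128\theta)\ge0 .\qedhere
\]
\end{proof}

\begin{Lma}\label{Lsweep}
Let $u$ be a finite energy solution of \eqref{ueq} on $D$, smooth up to the curve $r=\ell(z)$, $|z|<1$, with $|u-1|\le\theta/2$ on this curve. Then $|u-1|\le Cr^2$ near the origin.
\end{Lma}

\begin{proof}
The functions $k_\pm=(\pm u-1)_+$ satisfy $\Delta_3k_\pm\ge4k_\pm/r^2$. By \eqref{seven}, $k_\pm/r^2$ is subharmonic in $\R^7$ away from the axis. It belongs to $L^2(r^5\,dr\,dz)$, because the energy is finite. The axis has codimension $6$, so a cut-off argument shows that $k_\pm/r^2$ is subharmonic across it. Hence $u\le1+Cr^2$ near the origin. The function $k_-/r^2$ vanishes near the curve. Extended by zero, it is non-negative, subharmonic and compactly supported in $\R^7$, so it vanishes. Thus $u\ge-1$ in $D$.

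Let $\hat u=\min\{u,1\}$, which is a supersolution of \eqref{ueq}, and put $u_0=-1$. Suppose that $\hat u\ge u_\tau$ in $D$ for some $\tau\ge0$. The derivative of $2u^3-2u$ is at most $4$ on $[-1,1]$. So, by Lemma \ref{Lbar} and \eqref{seven}, the function $v=(\hat u-u_\tau)/r^2\ge0$ satisfies $\Delta_7v\le0$. On the curve we have $u_\tau\le1-\theta$, and so $v\ge\theta/(2\ell^2)\ge\theta/(2\Lambda_0)$ there.

The function $1/\Lambda_0$ is convex and at most $r^{-1/2}$ in $D$, and $\Delta_7r^{-4}=0$. For every $\eta>0$, the function $v-\theta/(2\Lambda_0)+\eta r^{-4}$ is therefore superharmonic and tends to $+\infty$ at the axis, tips included. The minimum principle gives
\[
\hat u-u_\tau\ge\frac{\theta r^2}{2\Lambda_0}\qquad\text{in }D .
\]
On the other hand $0\le\p_\tau u_\tau\le2r^2/\Lambda_0$. Hence $\hat u\ge u_{\tau+\theta/4}$. Starting from $\tau=0$ and letting $\tau\to\infty$, we obtain $u\ge1-2P/r^2\ge1-4\theta r^2/\ell^2$.
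\end{proof}

\noindent\textbf{Proof of Theorem \ref{th2} (completed).}
Let $\epsilon(z)$ be the energy on the slice at height $z$. By the weak $L^1$ estimate for the maximal function, there are $z_-\in(-\frac32,-\frac12)$ and $z_+\in(\frac12,\frac32)$ at which the maximal function of $\epsilon$ is at most $C\eps_0$. After a translation and a bounded dilation we may assume $z_\pm=\pm1$. The original origin is then a point of the axis with $|z|\le1/2$. The proof of Lemma \ref{Lsweep} applies equally near every such point.

The disc of radius $\ell(z)/2$ centred at $(\ell(z),z)$ lies at heights within $2\ell(z)/\kappa$ of $z_+$ or $z_-$. So it carries energy at most $C\eps_0\ell(z)/\kappa$. Rescale it to unit size. We obtain a solution of a uniformly elliptic equation in two variables, with cubic nonlinearity, for which $\nabla u$ and $1-u^2$ are small in $L^2$. By elliptic estimates, $u$ is within $\theta/2$ of $1$ or of $-1$ at the centre, provided $\eps_0$ is small. The sign is constant along the curve, and we may take it to be $+$.

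By Lemma \ref{Lsweep}, $v=(1-u)/r^2$ is bounded near the point under consideration. It solves $\Delta_7v=-6v^2+2r^2v^3$ off the axis, hence across it. Therefore $v$ is a smooth function of $(r^2,z)$, and $A=\frac v2\,\Im m(\ov x\,dx)$ is smooth.

Finally, for a connection of finite energy, $\varrho^{-1}YM(A,B_\varrho(y))\to0$ as $\varrho\to0$ at $\mathcal H^1$-almost every point $y$ of the axis. By scaling, the first part of the theorem applies at each such point. \hfill$\square$

\appendix
\section{Proofs of Lemmas \ref{Lcomp} and \ref{Ltest}}

\noindent\textbf{Proof of Lemma \ref{Lcomp}.}
By \eqref{poinc} we may assume that $A_k\rightharpoonup A$ in $L^2(U)$ and that $|A_k|^2dy\rightharpoonup\beta$ as measures on $\ov U$. Fix $\eta>0$, and choose a grid of cubes of side $\eta$ whose walls are $\beta$-null. Its cells $Q$, intersected with $U$, are convex.

On each $Q$, \eqref{poinc} gives $g_k$ with $\|A_k^{g_k}\|_{L^2(Q)}\le C\eta\|F_{A_k}\|_{L^2(Q)}$. By (b) we may assume $g_k\to g$ and $A_k^{g_k}\rightharpoonup A^g$. Put $h_k=g_kg^{-1}$. Then $h_k\to1$ in $L^2(Q)$ and $|A_k^{h_k}-A|=|A_k^{g_k}-A^g|$. Hence
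\begin{equation}\label{cells}
\limsup_k\sum_Q\|A_k^{h_k}-A\|^2_{L^2(Q)}\le C\eta^2,\qquad|dh_k|\le|A_k|+|A|+|A_k^{h_k}-A| .
\end{equation}

To patch the maps $h_k$ we use the projection argument of \cite{HKL}. Let $W$ be a thin neighbourhood of the walls. Let $\chi$ be a cut-off which vanishes near the walls and equals $1$ outside $W$. The map $v_k=\chi h_k+1-\chi$ takes values in the closed unit ball of $\mathbb H$. For $|p|<1/2$, let $\Pi_p$ be the radial projection from $p$ onto $S^3=SU(2)$. Then $|d(\Pi_pv_k)|\le C|dv_k|/|v_k-p|$, and $|\cdot|^{-2}$ is locally integrable in $\R^4$. Averaging over $p$ gives a map $\tilde h_k\in W^{1,2}(U,SU(2))$ which equals $h_k$ outside $W$ and satisfies
\[
\int_W|d\tilde h_k|^2\le C\int_W|dh_k|^2+o(1).
\]
Together with \eqref{cells} this yields
\[
\limsup_k\|A_k^{\tilde h_k}-A\|^2_{L^2(U)}\le C\eta^2+C\beta(\ov W)+C\int_W|A|^2 .
\]
Let $W$ shrink to the walls, and then let $\eta\to0$ along a diagonal subsequence. We get $d_U(A_k,A)\to0$.

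It remains to check the slicing condition. Choose gauges and a subsequence with $\sum_k\|A_k-A\|^2_{L^2}<\infty$. Almost every level hypersurface avoids $\bigcup_k\Gamma_k$. By the coarea formula and Fatou's lemma, on almost every level the restrictions of $A_k$ converge in $L^2$ to that of $A$, and a subsequence of them has bounded energy. In dimension $4$, the class of forms locally gauge equivalent to $L^4$ forms is sequentially weakly closed, modulo gauge, under an energy bound (see \cite{Riv-YM} and the introduction of \cite{CR}). By (b), the restriction of $A$ belongs to this class. \hfill$\square$

\medskip
\noindent\textbf{Proof of Lemma \ref{Ltest}.}
Let $\vartheta_+=\Im m(\ov x\,dx)/|x|^2$ and $\vartheta_-=\Im m(x\,d\ov x)/|x|^2$. Both forms are flat on $\R^4\setminus\{0\}$. For $\lambda>0$ and a constant $g_0\in SU(2)$ put
\[
A_+=\frac{\lambda^2\,\vartheta_+(x-e)}{\lambda^2+|x-e|^2},\qquad A_-=g_0^{-1}\,\frac{\lambda^2\,\vartheta_-(x+e)}{\lambda^2+|x+e|^2}\,g_0,\qquad a_\lambda=A_++A_- .
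\]
Here $A_+$ is a self-dual instanton and $A_-$ an anti-self-dual one, both in singular gauge. Denote their curvatures by $F_\pm$. Near $\pm e$, in the gauge in which $A_\pm$ is smooth, $a_\lambda$ is bounded and has curvature in $L^2$. The two charges cancel, so $\int\tr(F_{a_\lambda}\wedge F_{a_\lambda})=0$. With $T=A_+\wedge A_-+A_-\wedge A_+$ we obtain
\[
YM(a_\lambda)=2\|P_+F_{a_\lambda}\|_{L^2}^2=16\pi^2+4\int\langle F_+,T\rangle+2\|P_+T\|^2_{L^2} .
\]
Since $\int|A_\pm|^2=O(\lambda^2)$, and $|A_\pm|=O(\lambda^2)$ away from $\pm e$, we have $\|T\|^2_{L^2}=O(\lambda^6)$.

The Yang--Mills equation for $A_+$ gives $\int\langle F_+,dA_-+T\rangle=0$. The boundary terms at $\pm e$ and at infinity vanish. Since $dA_-=F_--A_-\wedge A_-$ and $\langle F_+,F_-\rangle=0$, it follows that
\[
\int\langle F_+,T\rangle=\int\langle F_+,A_-\wedge A_-\rangle .
\]
By flatness and Stokes' theorem,
\[
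\int_{B_1^4}\vartheta_-\wedge\vartheta_-=-\int_{B_1^4}d\vartheta_-=-\int_{B_1^4}d\,\Im m(x\,d\ov x)=-|B_1^4|\,dx\wedge d\ov x .
\]
Consequently $\lambda^{-2}A_-\wedge A_-$ is bounded in $L^1$ and concentrates at $-e$, with total integral a nonzero multiple of $g_0^{-1}(dx\wedge d\ov x)g_0$. Near $-e$, the form $\lambda^{-2}F_+$ converges uniformly to a pointwise conjugate of $dx\wedge d\ov x/|x-e|^4$. The region away from $-e$ contributes $O(\lambda^6|\log\lambda|)$ to the pairing. Thus
\[
\int\langle F_+,T\rangle=\lambda^4\big(J(g_0)+o(1)\big),
\]
where $J$ is a linear function of $\mathrm{Ad}(g_0)$ that does not vanish identically. Its mean over $SU(2)$ is zero, so we can choose $g_0$ with $J(g_0)<0$. Then $YM(a_\lambda)\le16\pi^2-c\lambda^4$ for small $\lambda$. By scaling, $\|\p_\lambda a_\lambda\|_{L^2(\R^4)}$ is bounded.

Now set $A(x,z)=a_{\lambda(z)}(x)$ with $\lambda(z)=\eta z(1-z)$ for $0<z<1$, and $A=0$ for other $z$. For small $\eta$,
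\[
\Eh(A)\le16\pi^2-c\eta^4,\qquad\Ev(A)\le C\eta^2<b/2 .
\]
Away from $\Gamma_*$ this connection is locally bounded in suitable gauges. A small sphere around a point of $\Gamma_*$ meets one of the two segments once, which gives the stated charges. Finally, $A$ decays like $|x|^{-3}$. Cutting it off at a large radius and mollifying changes the two energies as little as we wish. \hfill$\square$

\begin{thebibliography}{99}

\bibitem{AL} F. Almgren, E. Lieb, Singularities of energy minimizing maps from the ball to the sphere: examples, counterexamples, and bounds, Ann. of Math. 128 (1988).

\bibitem{BBC} F. Bethuel, H. Brezis, J.-M. Coron, Relaxed energies for harmonic maps, in Variational Methods (Paris, 1988), Birkh\"auser, 1990.

\bibitem{BC} H. Brezis, J.-M. Coron, Large solutions for harmonic maps in two dimensions, Comm. Math. Phys. 92 (1983).

\bibitem{BCL} H. Brezis, J.-M. Coron, E. Lieb, Harmonic maps with defects, Comm. Math. Phys. 107 (1986).

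\bibitem{CR} R. Caniato, T. Rivi\`ere, Coulomb gauges and regularity for stationary weak Yang--Mills connections in supercritical dimension, arXiv:2411.19910.

\bibitem{DWW} Z. Dai, H. Wang, W. Wang, Finiteness of singularities for higher-weight axially symmetric minimizers of the relaxed Dirichlet energy, arXiv:2611.07414.

\bibitem{HLW} X. Han, J. Li, Y. Wen, Nonclosure of stationary Yang--Mills connections under weak convergence, arXiv:2609.23338.

\bibitem{HKL} R. Hardt, D. Kinderlehrer, F.-H. Lin, Stable defects of minimizers of constrained variational principles, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 5 (1988).

\bibitem{HLP} R. Hardt, F.-H. Lin, C.-C. Poon, Axially symmetric harmonic maps minimizing a relaxed energy, Comm. Pure Appl. Math. 45 (1992).

\bibitem{MaR} L. Martinazzi, T. Rivi\`ere, Gluing instantons \`a la Brezis--Coron in dimension four and the dipole construction, arXiv:2404.16426.

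\bibitem{MeR} Y. Meyer, T. Rivi\`ere, A partial regularity result for a class of stationary Yang--Mills fields in high dimension, Rev. Mat. Iberoamericana 19 (2003).

\bibitem{PR} M. Petrache, T. Rivi\`ere, The resolution of the Yang--Mills Plateau problem in super-critical dimensions, Adv. Math. 316 (2017).

\bibitem{Riv0} T. Rivi\`ere, Applications harmoniques de $B^3$ dans $S^2$ ayant une ligne de singularit\'es, C. R. Acad. Sci. Paris 313 (1991).

\bibitem{Riv} T. Rivi\`ere, Everywhere discontinuous harmonic maps into spheres, Acta Math. 175 (1995).

\bibitem{Riv-YM} T. Rivi\`ere, The variations of Yang--Mills Lagrangian, arXiv:1506.04554.

\bibitem{TT} T. Tao, G. Tian, A singularity removal theorem for Yang--Mills fields in higher dimensions, J. Amer. Math. Soc. 17 (2004).

\bibitem{Tau} C. H. Taubes, Path-connected Yang--Mills moduli spaces, J. Differential Geom. 19 (1984).

\bibitem{Uh} K. Uhlenbeck, Connections with $L^p$ bounds on curvature, Comm. Math. Phys. 83 (1982).

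\bibitem{WY} A. Waldron, H. Yin, The Yang--Mills equation near instanton-anti-instanton configurations, arXiv:2604.15200.

\bibitem{Zie} D. Ziener, Nonconstant weakly harmonic maps with constant trace, arXiv:2609.14760.

\end{thebibliography}

\end{document}
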